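\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\setlength{\parskip}{1ex}

\title[Partial regularity in the Nash--Kuiper theorem]{Wild isometric embeddings
that are smooth outside a set of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider isometric embeddings of a closed Riemannian $n$-manifold in $\R^m$,
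$m\geq n+1$, and determine how small the singular set in the Nash--Kuiper theorem
can be. Whenever smooth isometric immersions exist locally, every short embedding
is a uniform limit of $C^1$ isometric embeddings which are smooth outside a
compact set of Hausdorff dimension $n-1$. This set can be made null for any
prescribed gauge $o(r^{n-1})$, and the conclusion fails for the gauge $r^{n-1}$.
In particular, the unit sphere has $C^1$ isometric embeddings in arbitrarily small
balls of $\R^3$ which consist of pieces of unit spheres, apart from a set of
dimension one.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\geq2$ and $m\geq n+1$, and let $(M,g)$ be a smooth closed connected
Riemannian $n$-manifold. We study the isometric immersion equation
\begin{equation}\label{eq:iso}
u^*e=g,
\end{equation}
where the unknown is a map $u:M\to\R^m$ and $e$ is the Euclidean metric. A map is
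\emph{short} if $u^*e\leq g$, and \emph{strictly short} at the points where
$g-u^*e$ is positive definite.

Smooth solutions of \eqref{eq:iso} in low codimension are often rigid. The unit
sphere has only one up to congruence in $\R^3$, and a flat torus has none. In
contrast, Nash \cite{Nash} and Kuiper \cite{Kuiper} showed that every short
immersion or embedding is a uniform limit of $C^1$ isometric immersions or
embeddings. Their method became the prototype of convex integration
\cite{Gromov}.

Much work has gone into locating the boundary between these two behaviours on the
H\"older scale. Positively curved surfaces are rigid in $C^{1,\theta}$ for
$\theta>\frac23$, by a theorem of Borisov (see \cite{CDS}). Flexibility for small
$\theta$ has been proved with successively better exponents in
\cite{Borisov,CDS,DIS,CS,CHI}, among other works. These schemes place corrugations
throughout the region where the initial map is strictly short, and they do not
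provide any point of that region near which the limit is $C^2$.

A second way to measure regularity is by the size of the singular set. For the
equations of fluid mechanics, Buckmaster--Colombo--Vicol \cite{BCV} and
De Rosa--Haffter \cite{DH}, building on the gluing technique of Isett
\cite{Isett}, obtained convex integration solutions which are smooth outside a
fractal set of times. For \eqref{eq:iso}, small singular sets are available once
the $C^1$ requirement is dropped: Burago and Zalgaller \cite{BZ} constructed
piecewise linear isometric embeddings of polyhedral surfaces in $\R^3$. In a
different direction, B\"ar and Hanke \cite{BH} constructed $C^{1,1}$ surfaces which
are analytic with constant curvature on a dense open set, but there the metric is
not prescribed. We have not found in the literature an answer to the following
question: can the $C^1$ solutions of Nash and Kuiper be smooth almost everywhere,
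and if so, how small can their singular set be?

In this paper we answer this question and find the exact threshold. A necessary
condition for smoothness near a point is that \eqref{eq:iso} have a smooth local
solution there. We therefore fix a closed set $Z\subset M$, possibly empty, and a
family of smooth isometric immersions $\iota:U_\iota\to\R^m$ whose open domains
cover $M\setminus Z$. We call them \emph{models}. A map is \emph{locally a model}
on an open set if, near each point of that set, it equals $\gamma\circ\iota$ for
some model $\iota$ and some isometry $\gamma$ of $\R^m$. A \emph{gauge} is a
continuous, strictly increasing function $h:[0,\infty)\to[0,\infty)$ with $h(0)=0$,
and $\HH^h$ is the associated Hausdorff measure.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $h$ be a gauge with $h(r)/r^{n-1}\to0$ as $r\to0$. For every smooth short
immersion $u_*:M\to\R^m$ and every $\eps>0$, there exist a map $u\in C^1(M;\R^m)$
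and a compact set $S\subset M$ such that
\begin{itemize}
\item $u^*e=g$ and $\|u-u_*\|_{C^0}\leq\eps$,
\item $u$ is locally a model, and in particular smooth, on $M\setminus S$,
\item $\HH^h(S\setminus Z)=0$,
\item $u$ is an embedding if $u_*$ is an embedding.
\end{itemize}
\end{thm}

The choice $h(r)=r^{n-1}/\log(2+1/r)$ gives $\dim_{\HH}(S\setminus Z)\leq n-1$. For
a surface, smooth models in $\R^3$ exist near points where the Gauss curvature $K$
is nonzero, and on open sets where it vanishes. If the metric is real-analytic,
then analytic models exist everywhere by the Janet--Cartan theorem. We refer to
\cite{HanHong} for these classical facts. They lead to the following special cases.

\begin{cor}\label{cor:examples}
\begin{enumerate}
\item Every short embedding in $\R^3$ of a closed real-analytic Riemannian surface
is a uniform limit of $C^1$ isometric embeddings which are real-analytic outside a
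compact set of dimension at most $1$.
\item The unit sphere $\mathbb S^n$ has a $C^1$ isometric embedding in any ball of
$\R^{n+1}$ which, outside a compact set of dimension at most $n-1$, is locally
congruent to the standard embedding.
\item Every flat $n$-torus has a $C^1$ isometric embedding in $\R^{n+1}$ which is
locally affine outside a compact set of dimension at most $n-1$.
\item For any smooth closed Riemannian surface, every short embedding in $\R^3$ is
a uniform limit of $C^1$ isometric embeddings which are smooth on a dense open set.
This set has full measure if $\partial\{K\neq0\}$ has measure zero.
\end{enumerate}
\end{cor}

Our second result shows that Theorem \ref{thm:main} is sharp.

\begin{thm}\label{thm:rigid}
Let $u\in C^1(M;\R^m)$ solve \eqref{eq:iso} and be smooth outside a compact set $S$.
\begin{enumerate}
\item Suppose that $m=n+1$, that $g$ has positive sectional curvature, and that
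$\HH^{n-1}(S)=0$. Then $u$ is an embedding onto the boundary of a convex body.
\item Suppose that the second fundamental form of $u$ is bounded by $\Lambda$ on
$M\setminus S$. Suppose also that either $S$ has $\sigma$-finite
$\HH^{n-1}$ measure, or $u\in C^{1,\theta}$ and $\HH^{n-1+\theta}(S)=0$ for some
$\theta\in(0,1)$. Then $u\in C^{1,1}$, and $u(M)$ lies in no ball of radius less
than $1/\Lambda$.
\end{enumerate}
\end{thm}

A convex hypersurface inside a ball has no more area than the boundary of the ball.
Thus part (1) shows that the gauge $r^{n-1}$ is not allowed in Theorem
\ref{thm:main}, even if one only asks for smoothness outside $S$. For $n=2$, the
embedding in part (1) is unique up to congruence by Pogorelov's theorem
\cite{Pog1}. Part (2) shows that, for small balls, the singular set in Corollary
\ref{cor:examples}(2) cannot have $\sigma$-finite $\HH^{n-1}$ measure, and that the
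embedding cannot belong to any class $C^{1,\theta}$.

The proof of Theorem \ref{thm:main} alternates two operations. The first is the
usual Nash--Kuiper stage, which makes the metric error small. The second moves the
remaining error into a thin set, and leaves an exact smooth solution elsewhere,
which is never modified again. This alternation is the strategy of \cite{BCV,DH}.
There, exact solutions come from the initial value problem, and they are glued over
short time intervals. Here we obtain them by reflecting a model back and forth
between pairs of close parallel mirrors. Reflection preserves the metric exactly,
whatever the curvature. If the mirrors are almost tangent to the model, it also
changes the differential very little. Such foldings are classical: they appear in
Pogorelov's mirror buckling of shells \cite{Pog2} and in Brehm's extension theorem
\cite{Brehm}.

The main difficulty is to smooth the creases in a way that lets the iteration
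continue. Simply rounding a crease leaves the lengths along it unchanged. The
resulting map is not strictly short, and the next stage has no room to act. We
round the creases, and the edges of each folded piece, in such a way that the map
is strictly short at every point where it is not isometric. The need for such a
condition next to an exactly isometric region is familiar from the extension
problem studied by Hungerb\"uhler and Wasem \cite{HW}.

\begin{rem}
No loss comes from the set $Z$. If we take all smooth local solutions as models,
then $Z$ is the set of points near which there is none, and it belongs to the
singular set of every solution of \eqref{eq:iso}.
\end{rem}

\subsection*{Further comments and open questions}

We do not obtain H\"older continuity of $du$, and Theorem \ref{thm:rigid}(2) shows
that in general this is impossible for the solutions of Theorem \ref{thm:main}. It
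would be interesting to know whether, for small $\theta>0$, there are
$C^{1,\theta}$ solutions as in Corollary \ref{cor:examples}(2) whose singular set
has the least possible dimension $n-1+\theta$. We also do not know whether a
singular set of finite positive $\HH^{n-1}$ measure can be achieved if the second
fundamental form is allowed to be unbounded.

\subsection*{Outline of the Paper}

Section \ref{sec:prelim} fixes notation, states the iterative step as Proposition
\ref{prop:iter}, and deduces Theorem \ref{thm:main} from it. Section \ref{sec:iter}
reduces Proposition \ref{prop:iter} to a folding construction on a single simplex,
which is carried out in Section \ref{sec:fold}. Theorem \ref{thm:rigid} is proved
in Section \ref{sec:rigid}.

\section{Preliminaries and the iteration scheme}\label{sec:prelim}

The letter $C$ denotes constants which depend only on $n$ and $m$. We write
$\|\cdot\|_0$ for the supremum norm, where tensors are measured by their operator
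norm with respect to $g$. The \emph{defect} of a map $u$ is
\[
D_u:=g-u^*e .
\]
For $r>0$ we set $M_r:=\{x\in M:\dist(x,Z)\geq r\}$, with $M_r=M$ if $Z$ is empty.

The gauge $h$ of Theorem \ref{thm:main} is fixed until the end of Section
\ref{sec:fold}. The \emph{content} of $A\subset M$ is
\[
c(A):=\inf\Big\{\sum_i h(\diam A_i):A\subset\bigcup_iA_i\Big\}.
\]
It is countably subadditive, and $c(A)=0$ if and only if $\HH^h(A)=0$. We call such
sets \emph{thin}, and we use two elementary facts.
\begin{enumerate}
\item[(T1)] A countable union of smooth hypersurfaces is thin. This holds because
$h(r)=o(r^{n-1})$.
\item[(T2)] If compact sets $A_k$ decrease to a thin set, then $c(A_k)\to0$. Indeed,
since $h$ is continuous, a thin set has open neighborhoods of arbitrarily small
content, and each of them contains $A_k$ for large $k$.
\end{enumerate}

\subsection{Formulation of the iterative argument}

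We keep track of a closed set on which the equation holds, and of an open set on
which the solution has reached its final form.

\begin{defn}\label{def:adm}
A triple $(u,E,G)$ is \emph{admissible} if $u:M\to\R^m$ is smooth, $E\subset M$ is
closed, $G\subset E$ is open in $M$, and
\begin{enumerate}
\item[(i)] $D_u=0$ on $E$, and $D_u$ is positive definite on $M\setminus E$,
\item[(ii)] $u$ is locally a model on $G$,
\item[(iii)] $E\setminus G$ is thin.
\end{enumerate}
\end{defn}

The iterative step reads as follows.

\begin{prop}[Iteration]\label{prop:iter}
Let $(u,E,G)$ be admissible with $\|D_u\|_0\leq\delta\leq\frac1{10}$. For all
$\delta'\in(0,\delta]$ and $\eps>0$, there is an admissible triple $(u',E',G')$ with
$E\subset E'$, $G\subset G'$ and $u'=u$ on $E$, such that
\begin{gather}
\|D_{u'}\|_0\leq\delta',\qquad \|u'-u\|_0\leq\eps,\qquad
\|du'-du\|_0\leq C\sqrt\delta,\label{eq:iter1}\\
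c(M_\eps\setminus G')\leq\eps.\label{eq:iter2}
\end{gather}
\end{prop}

We postpone the proof to Section \ref{sec:iter}, and first derive the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main} via Proposition \ref{prop:iter}]
Let $\delta_q=4^{-q}\delta_0$, where $\delta_0\leq\frac1{10}$ is so small that
$C\sum_q\sqrt{\delta_q}\leq\frac14$ for the constant in \eqref{eq:iter1}.

By the Nash--Kuiper theorem \cite{Nash,Kuiper}, there is a $C^1$ isometric immersion
within $\eps/4$ of $u_*$, which is an embedding if $u_*$ is. We multiply it by a
constant slightly less than $1$, and approximate the result in $C^1$ by a smooth
map. This gives a smooth, strictly short $u_0$ with
\[
\|D_{u_0}\|_0\leq\delta_0,\qquad\|u_0-u_*\|_0\leq\eps/2,
\]
which is again an embedding if $u_*$ is. The triple $(u_0,\emptyset,\emptyset)$ is
admissible.

Let $\eps_0\in(0,\eps/4]$, to be chosen below, and put $\eps_q=2^{-q}\eps_0$. We
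apply Proposition \ref{prop:iter} repeatedly, with parameters
$(\delta_q,\delta_{q+1},\eps_q)$, to obtain admissible triples $(u_q,E_q,G_q)$. By
\eqref{eq:iter1}, the maps $u_q$ converge in $C^1$ to a solution $u$ of
\eqref{eq:iso} with
\begin{equation}\label{eq:close}
\|u-u_0\|_0\leq2\eps_0,\qquad\|du-du_0\|_0\leq\tfrac14.
\end{equation}
Since $u=u_q$ on $G_q$, the map $u$ is locally a model outside the compact set
\[
S:=M\setminus\bigcup_qG_q .
\]
For fixed $r>0$ and all large $q$ we have
$S\cap M_r\subset M_{\eps_q}\setminus G_{q+1}$. Hence $S\cap M_r$ is thin by
\eqref{eq:iter2}, and so is $S\setminus Z=\bigcup_k(S\cap M_{1/k})$.

Finally, suppose that $u_0$ is an embedding. As $u_0^*e\geq\frac9{10}g$, there is
$r_0>0$ such that $|u_0(x)-u_0(y)|\geq\frac12\dist(x,y)$ whenever
$\dist(x,y)\leq r_0$. The map $u-u_0$ is $\frac14$-Lipschitz by \eqref{eq:close}, so
$u$ separates such pairs of points. It separates the remaining pairs if
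\[
4\eps_0<\min\{|u_0(x)-u_0(y)|:\dist(x,y)\geq r_0\},
\]
and we choose $\eps_0$ accordingly.
\end{proof}

\section{Proof of Proposition \ref{prop:iter}}\label{sec:iter}

There are three steps. Corrugation reduces the defect. Flattening makes the map
affine, in suitable coordinates, on a family of simplices. Folding then replaces
each affine piece by an exact solution on all but a set of small content.

\subsection{The corrugation step}

We use one stage of the classical scheme, in the following form.

\begin{lem}[Nash \cite{Nash}, Kuiper \cite{Kuiper}]\label{lem:NK}
Let $u:M\to\R^m$ be smooth with $\frac12g\leq u^*e\leq g$. Let $H$ be a smooth
symmetric $2$-tensor with $\|H\|_0\leq1$ which is positive definite on an open set
$\Omega$, and let $\chi\in C_c^\infty(\Omega;[0,1])$. For every $\tau>0$ there is a
smooth map $v$, equal to $u$ outside $\supp\chi$, such that
\[
\|v-u\|_0+\|v^*e-u^*e-\chi^2H\|_0\leq\tau,\qquad\|dv-du\|_0\leq C\|H\|_0^{1/2}.
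\]
\end{lem}

Detailed accounts are given in \cite[Section 2]{DL} and \cite{CDS}. One writes
$H=\sum_ja_j^2\,d\psi_j\otimes d\psi_j$ near $\supp\chi$, with a number of nonzero
terms at each point bounded in terms of $n$. One then adds one corrugation for each
term, with amplitude $\chi a_j$. A corrugation does not change the map where its
amplitude vanishes.

\begin{cor}\label{cor:NK}
Let $(u,E,G)$ be admissible with $\|D_u\|_0\leq\delta\leq\frac1{10}$, and let
$0<\delta_1\leq\delta$ and $\eps>0$. There is a map $v$, equal to $u$ near $E$, such
that $(v,E,G)$ is admissible and
\[
\|D_v\|_0\leq\delta_1,\qquad\|v-u\|_0\leq\eps,\qquad\|dv-du\|_0\leq C\sqrt\delta.
\]
\end{cor}

\begin{proof}
The set $\{|D_u|\geq\delta_1/2\}$ is a compact subset of $\Omega=M\setminus E$.
Choose $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on it, and apply Lemma
\ref{lem:NK} with $H=(1-\delta_1/2)D_u$. Up to an error of size $\tau$ supported in
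$\supp\chi$, the new defect is
\[
\big(1-(1-\delta_1/2)\chi^2\big)D_u .
\]
This tensor has norm at most $\delta_1/2$ everywhere, and it is uniformly positive
definite on $\supp\chi$. It remains to take $\tau$ small.
\end{proof}

\subsection{The flattening step}

Let $p$ lie in the domain of a model $\iota$. After composing $\iota$ with an
isometry of $\R^m$, we may assume that $\iota(p)=0$ and
$d\iota(T_pM)=\R^n\times\{0\}$. The first $n$ components of $\iota$ are then
coordinates near $p$, in which
\begin{equation}\label{eq:graph}
\iota(x)=(x,\eta(x)),\qquad|X|_g^2=|X|^2+|D\eta(x)X|^2,\qquad D\eta(0)=0 .
\end{equation}
We call this a \emph{graph chart}. In such a chart, $|X|$ always denotes the
Euclidean norm, so that $|X|\leq|X|_g$.

\begin{defn}\label{def:cell}
A \emph{$\delta$-cell} of a map $u$ is an open $n$-simplex $\Delta$ in a graph
chart, with closure inside the chart, on which $|D\eta|\leq\sqrt\delta$ and
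$u(x)=Lx+b$. Here $b\in\R^m$, and $L:\R^n\to\R^m$ is a linear map with
\begin{equation}\label{eq:L}
(1-3\delta)|X|^2\leq|LX|^2<|X|^2\qquad\text{for all }X\neq0 .
\end{equation}
\end{defn}

\begin{prop}[Flattening]\label{prop:flat}
Let $(u,E,G)$ be admissible with $\|D_u\|_0\leq\delta\leq\frac1{10}$, and let
$\eps>0$. There is a map $\tilde u$, equal to $u$ near $E$, such that
$(\tilde u,E,G)$ is admissible and $\|\tilde u-u\|_{C^1}\leq\eps$. Moreover,
$\tilde u$ has finitely many disjoint $\delta$-cells $\Delta_i\subset M\setminus E$
with
\[
c\Big(M_\eps\setminus\Big(G\cup\bigcup_i\Delta_i\Big)\Big)\leq\eps .
\]
\end{prop}

\begin{proof}
For $d>0$ let $A=\{x\in M_\eps:\dist(x,E)\geq d\}$. Since
$\partial E\subset E\setminus G$, every point of $M_\eps\setminus(G\cup A)$ is within
distance $d$ of the compact thin set $E\setminus G$. By (T2), we may fix $d$ so that
$c(M_\eps\setminus(G\cup A))\leq\eps/3$.

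At the center of a graph chart around a point of $A$, the metric $g$ is Euclidean.
By continuity and compactness, $A$ is therefore covered by finitely many open
coordinate balls $B_a$ of graph charts, with
$\overline{B_a}\cap E=\emptyset$, such that
\begin{equation}\label{eq:ball}
|D\eta|\leq\sqrt\delta,\qquad(1-2\delta)|X|^2\leq|Du\,X|^2<|X|^2\qquad
\text{on }\overline{B_a},\text{ for }X\neq0 .
\end{equation}
Put $O_a=B_a\setminus\bigcup_{b<a}\overline{B_b}$ and $Y=\bigcup_a\partial B_a$. The
open sets $O_a$ are disjoint, they cover $A\setminus Y$, and
$\partial O_a\subset Y$. Write $Y_s$ for the closed $s$-neighborhood of $Y$. By (T1)
and (T2), we may fix $s>0$ with $c(Y_s)\leq\eps/3$. Choose
$\zeta_a\in C_c^\infty(O_a)$ equal to $1$ on $O_a\setminus Y_{s/2}$.

In the chart of $B_a$, take a fixed periodic triangulation of $\R^n$ and scale it by
a small factor $\ell$. Let $u_\ell$ be the piecewise affine interpolant of $u$. Let
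$\varphi_\tau$ be an even mollifier supported in the ball of radius $\tau\leq\ell$,
and set
\[
\tilde u=u+\zeta_a\,(u_\ell*\varphi_\tau-u)\qquad\text{on }O_a .
\]
Outside $\bigcup_aO_a$ we set $\tilde u=u$. As $\ell\to0$, we have $u_\ell\to u$ in
$W^{1,\infty}$ near $\supp\zeta_a$, and so $\tilde u\to u$ in $C^1$, uniformly in
$\tau\leq\ell$. We fix $\ell$ so small that $\|\tilde u-u\|_{C^1}\leq\eps$, that
$D\tilde u$ satisfies \eqref{eq:L} on each $O_a$, and that every closed simplex
$\sigma$ which meets $O_a\setminus Y_s$ lies in $O_a\setminus Y_{s/2}$. In
particular, $(\tilde u,E,G)$ is admissible.

For each such simplex $\sigma$ and small $\tau$, the set
$\{x\in\sigma:\dist(x,\partial\sigma)>\tau\}$ is an open simplex on which
$\tilde u=u_\ell$ is affine. These are the cells $\Delta_i$. The points of
$A\setminus Y_s$ which they miss lie in the $\tau$-neighborhoods of the finitely
many boundaries $\partial\sigma$. By (T1) and (T2), these points form a set of
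content at most $\eps/3$ when $\tau$ is small.
\end{proof}

\subsection{The folding step}

The following proposition is the core of the argument. It is proved in Section
\ref{sec:fold}.

\begin{prop}[Folding]\label{prop:fold}
Let $\Delta$ be a $\delta$-cell of $u$ with $\delta\leq\frac1{10}$, and let $\eps>0$.
There exist a smooth map $v:\Delta\to\R^m$, a compact set $E_\Delta\subset\Delta$ and
an open set $G_\Delta\subset E_\Delta$ such that
\begin{enumerate}
\item[(a)] $v=u$ outside a compact subset of $\Delta$, $\|v-u\|_0\leq\eps$, and
$\|dv-du\|_0\leq C\sqrt\delta$,
\item[(b)] $D_v=0$ on $E_\Delta$, $D_v$ is positive definite on
$\Delta\setminus E_\Delta$, and $v$ is locally a model on $G_\Delta$,
\item[(c)] $E_\Delta\setminus G_\Delta$ is thin, and
$c(\Delta\setminus G_\Delta)\leq\eps$.
\end{enumerate}
\end{prop}

\subsection{Proof of the main iterative proposition}

\begin{proof}[Proof of Proposition \ref{prop:iter}]
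Let $\delta_1\in(0,\delta']$ be small. Corollary \ref{cor:NK} gives an admissible
triple $(u_1,E,G)$ with
\[
\|D_{u_1}\|_0\leq\delta_1,\qquad\|u_1-u\|_0\leq\eps/3,\qquad
\|du_1-du\|_0\leq C\sqrt\delta .
\]
Next we apply Proposition \ref{prop:flat} to $u_1$, with $\delta_1$ in place of
$\delta$ and with accuracy $\min\{\eps/3,\sqrt{\delta_1}\}$. This gives a map $u_2$
with disjoint $\delta_1$-cells $\Delta_1,\dots,\Delta_I$. Finally, we apply
Proposition \ref{prop:fold} in each cell, with accuracy $\eps/(3I)$. Let $u'$ be the
resulting smooth map, equal to $u_2$ outside the cells, and put
\[
E'=E\cup\bigcup_iE_{\Delta_i},\qquad G'=G\cup\bigcup_iG_{\Delta_i}.
\]

The triple $(u',E',G')$ is admissible by (b) and (c), and $u'=u$ on $E$. We have
$\|u'-u\|_0\leq\eps$ and $c(M_\eps\setminus G')\leq\eps/3+\eps/3$. Also
$\|du'-du_1\|_0\leq C\sqrt{\delta_1}$, which gives the last bound in
\eqref{eq:iter1}. Since $u'$ and $u_1$ are both short,
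\[
\|D_{u'}\|_0\leq\|D_{u_1}\|_0+2\|du'-du_1\|_0\leq\delta_1+C\sqrt{\delta_1}.
\]
This is at most $\delta'$ if $\delta_1$ was chosen small enough.
\end{proof}

\section{Folding estimates}\label{sec:fold}

We now prove Proposition \ref{prop:fold}. On the cell we have $u=\Pi\circ\iota+b$,
where $\Pi:\R^n\times\R^{m-n}\to\R^m$ is the linear map
\[
\Pi(x,y)=Lx .
\]
We first write $\Pi$ as a product of projections onto hyperplanes. We then
approximate each projection by a map which is a local isometry outside a family of
thin slabs.

\subsection{Factorization into projections}

For a unit vector $N\in\R^m$, let $P_Ny=y-(N\cdot y)N$. We identify $\R^n$ with
$\R^n\times\{0\}\subset\R^m$.

\begin{lem}\label{lem:factor}
There exist unit vectors $N_1,\dots,N_m\in\R^m$ and $Q\in O(m)$ such that
\[
\Pi=Q\,P_{N_m}\cdots P_{N_1},\qquad
|N_j\cdot X|\leq\sqrt{3n\delta}\,|X|\quad\text{for all }X\in\R^n\text{ and all }j.
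\]
\end{lem}

\begin{proof}
By \eqref{eq:L} and the singular value decomposition, there are an orthonormal basis
$a_1,\dots,a_n$ of $\R^n$ and orthonormal vectors $f_1,\dots,f_n\in\R^m$ with
$La_i=\cos\theta_i\,f_i$ and $\sin^2\theta_i\leq3\delta$.

Let $N_1,\dots,N_{m-n}$ be the last $m-n$ coordinate vectors. The product of the
corresponding projections is the orthogonal projection onto $\R^n$. Starting from
$\nu_0=N_{m-n}$, define for $1\leq i\leq n$
\[
\nu_i=\cos\theta_i\,\nu_{i-1}+\sin\theta_i\,a_i,\qquad
a_i'=\cos\theta_i\,a_i-\sin\theta_i\,\nu_{i-1},
\]
and let $N_{m-n+i}=\nu_i$. Each step is a rotation in the plane spanned by $a_i$ and
$\nu_{i-1}$. Hence the vectors $a_1',\dots,a_i',\nu_i,a_{i+1},\dots,a_n$ are
orthonormal for every $i$.

It follows that $P_{\nu_l}$ fixes $a_i$ for $l<i$ and fixes $a_i'$ for $l>i$, while
$P_{\nu_i}a_i=\cos\theta_i\,a_i'$. Thus
$P_{\nu_n}\cdots P_{\nu_1}a_i=\cos\theta_i\,a_i'$, and we take any $Q\in O(m)$ with
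$Qa_i'=f_i$. The component of $\nu_i$ in $\R^n$ has squared length at most
$\sum_l\sin^2\theta_l\leq3n\delta$.
\end{proof}

\subsection{Rounded mirrors}

Given a unit vector $N$, a step $s\in(0,1)$ and an offset $t\in\R$, we define
\begin{equation}\label{eq:F0}
F^0(y)=P_Ny+\dist(N\cdot y,\,t+2s\Z)\,N,\qquad T=t+s\Z .
\end{equation}
Between consecutive hyperplanes $\{N\cdot y\in T\}$, the map $F^0$ agrees with an
isometry of $\R^m$. The next lemma smooths it, and makes it strictly short in
\emph{all} directions near these hyperplanes.

\begin{lem}\label{lem:mirror}
Let $R\geq1$ and $0<\kappa<s/2$. There is a smooth map $F:\R^m\to\R^m$ such that,
for all $|y|\leq R$ and $Y\in\R^m\setminus\{0\}$,
\begin{enumerate}
\item[(i)] $|F(y)-P_Ny|\leq2s$ and $|DF(y)Y-Y|\leq2|N\cdot Y|+s|Y|$,
\item[(ii)] if $\dist(N\cdot y,T)\geq\kappa$, then $F(y)=F^0(y)$ and
$DF(y)\in O(m)$,
\item[(iii)] if $\dist(N\cdot y,T)<\kappa$, then $|DF(y)Y|<|Y|$.
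\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho$ be the convolution of $z\mapsto\dist(z,t+2s\Z)$ with a smooth even
probability density which is positive exactly on $(-\kappa,\kappa)$. Then
$0\leq\rho\leq s$, and $\rho$ agrees with the original function where
$\dist(z,T)\geq\kappa$. The smooth periodic function $\sigma=1-(\rho')^2$ vanishes
on that set and is positive elsewhere. For a small $\beta\in(0,1)$, let
$\mu=\beta\sigma^3$, and define
\[
F(y)=(1-\mu(z))\,P_Ny+\rho(z)N,\qquad z=N\cdot y .
\]
With $Y_N=N\cdot Y$, its differential is
\[
DF(y)Y=(1-\mu)P_NY-\mu'\,Y_N\,P_Ny+\rho'\,Y_N\,N .
\]
Property (i) follows for small $\beta$. Property (ii) holds because $\mu=\mu'=0$ and
$|\rho'|=1$ wherever $\sigma=0$.

Suppose now that $\sigma(z)>0$. We apply the inequality
$|(1-\mu)a+\mu b|^2\leq(1-\mu)|a|^2+\mu|b|^2$ with $a=P_NY$ and
$b=-\mu^{-1}\mu'Y_NP_Ny$. Since $(\mu')^2/\mu=9\beta\sigma(\sigma')^2$, we obtain
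\[
|DF(y)Y|^2\leq(1-\mu)|P_NY|^2+\big(1-\sigma+9\beta R^2\sigma(\sigma')^2\big)Y_N^2 .
\]
If $9\beta R^2\sup(\sigma')^2\leq\frac12$, the right-hand side is at most
$(1-\mu)|P_NY|^2+(1-\sigma/2)Y_N^2$. This proves (iii).
\end{proof}

\subsection{Proof of the folding proposition}

\begin{proof}[Proof of Proposition \ref{prop:fold}]
We work in the graph chart \eqref{eq:graph} of the cell. The parameters are chosen
in the order in which they appear.

\emph{Step 1: Making room near the boundary of the cell.}
Write $\Delta=\{l_0<0,\dots,l_n<0\}$ with affine functions $l_i$. For large $k$, put
\[
\psi=\sum_{i=0}^ne^{kl_i},\qquad K=\{\psi\leq1\}.
\]
The Hessian of $\psi$ is positive definite, since the gradients of the $l_i$ span
$\R^n$. The set $K$ is a compact subset of $\Delta$. For large $k$ we have
$\min\psi<1$, so $\partial K=\{\psi=1\}$ is a smooth hypersurface. As $k\to\infty$,
the compact sets $\overline\Delta\cap\{\psi\geq1\}$ decrease to $\partial\Delta$. By
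(T1) and (T2), we may fix $k$ so that
\begin{equation}\label{eq:core}
c(\Delta\setminus\operatorname{int}K)\leq\eps/2 .
\end{equation}

Let $\phi=f\circ\psi$, where $f$ is smooth, $f=0$ on $(-\infty,1]$, and $f',f''>0$
on $(1,\infty)$. Then $\nabla\phi$ and $\nabla^2\phi$ vanish on $K$, and
$\nabla^2\phi$ is positive definite outside $K$. Choose an open set $U$ with
$K\subset U\Subset\Delta$, and $\zeta\in C_c^\infty(\Delta)$ with $\zeta=1$ on $U$.
For small $\alpha>0$, define
\[
w(x)=\big(x-\alpha\,\zeta(x)\nabla\phi(x),\ \eta(x)\big)\in\R^m .
\]
On $U$ we have $|Dw\,X|^2=|X-\alpha\nabla^2\phi\,X|^2+|D\eta\,X|^2$. Moreover
$\Pi w+b=u-\alpha L(\zeta\nabla\phi)$, and $u$ is uniformly strictly short on
$\Delta$ by \eqref{eq:L}. We may therefore fix $\alpha$ so small that
\begin{enumerate}
\item[(W1)] $w=\iota$ and $Dw=D\iota$ on $K$, and $w$ is strictly short on
$U\setminus K$,
\item[(W2)] $\Pi w$ is strictly short on $\Delta$, and
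$\|\Pi w+b-u\|_{C^1}\leq\min\{\eps/2,\sqrt\delta\}$,
\item[(W3)] $|Dw\,X-X|\leq2\sqrt\delta\,|X|$ on $\Delta$, for all $X\in\R^n$.
\end{enumerate}
Finally, fix $\chi\in C_c^\infty(U;[0,1])$ equal to $1$ near $K$. Since
$\supp d\chi$ is a compact subset of $U\setminus K$, (W1) gives $\lambda>0$ with
\begin{equation}\label{eq:room}
|Dw\,X|\leq(1-\lambda)|X|_g\qquad\text{on }\supp d\chi .
\end{equation}

\emph{Step 2: The new map.}
Take $N_j$ and $Q$ from Lemma \ref{lem:factor}, and put $R=\|w\|_0+2m$. Fix
$s\in(0,\sqrt\delta]$ so small that
\begin{equation}\label{eq:s}
2ms\leq\eps/2,\qquad 2ms\,\|d\chi\|_0\leq\min\{\lambda/2,\sqrt\delta\}.
\end{equation}
Let $t_1,\dots,t_m\in\R$ and $\kappa\in(0,s/2)$ be arbitrary for now; we choose them
in Step 4. Let $F_j^0$, $T_j$ and $F_j$ be given by \eqref{eq:F0} and Lemma
\ref{lem:mirror}, with $N=N_j$ and $t=t_j$. Define $w_0=w$ and $w_j=F_j\circ w_{j-1}$,
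and set
\begin{equation}\label{eq:v}
v=b+\chi\,Qw_m+(1-\chi)\,\Pi w .
\end{equation}
Projections are $1$-Lipschitz, so Lemma \ref{lem:mirror}(i) gives by induction
$|w_j-P_{N_j}\cdots P_{N_1}w|\leq2js$. In particular, all the $w_j$ take values in
the ball of radius $R$, and
\begin{equation}\label{eq:C0}
\|Qw_m-\Pi w\|_0\leq2ms .
\end{equation}
Hence $\|v-u\|_0\leq\eps$, and clearly $v=u$ outside $\supp\zeta$.

To estimate the differential, fix $X\in\R^n$ and let $Y_j=Dw_j\,X$. By Lemma
\ref{lem:mirror} and (W3), $|Y_j|\leq|Y_0|\leq3|X|$. Lemma \ref{lem:mirror}(i) and
Lemma \ref{lem:factor} then give
\[
|Y_j-X|\leq|Y_{j-1}-X|+2|N_j\cdot Y_{j-1}|+s|Y_{j-1}|
\leq3|Y_{j-1}-X|+C\sqrt\delta\,|X| .
\]
Together with (W3), this yields $|Y_m-X|\leq C\sqrt\delta\,|X|$. The same induction
applies with $P_{N_j}$ in place of $DF_j$. Therefore $QY_m$ and $\Pi Y_0$ are both
within $C\sqrt\delta\,|X|$ of $QX$. We now differentiate \eqref{eq:v}:
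\begin{equation}\label{eq:dv}
Dv\,X=\chi\,QY_m+(1-\chi)\,\Pi Y_0+d\chi(X)\,(Qw_m-\Pi w).
\end{equation}
Using \eqref{eq:s}, \eqref{eq:C0} and (W2), we conclude that
$\|dv-du\|_0\leq C\sqrt\delta$. This proves (a).

\emph{Step 3: The defect.}
Let $z_j=N_j\cdot w_{j-1}$, and define
\begin{align*}
E_\Delta&=\{x\in K:\dist(z_j(x),T_j)\geq\kappa\text{ for all }j\},\\
G_\Delta&=\{x\in\operatorname{int}K:\dist(z_j(x),T_j)>\kappa\text{ for all }j\}.
\end{align*}
Near $K$ we have $v=b+Qw_m$, and on $K$ we have $w=\iota$ and $Dw=D\iota$. At a point
of $E_\Delta$, all the matrices $DF_j(w_{j-1})$ are orthogonal, so $D_v=0$. Near a
point of $G_\Delta$, each $F_j$ acts as a fixed isometry of $\R^m$, so $v$ is locally
a model. At a point of $K\setminus E_\Delta$, none of these matrices increases
lengths and at least one strictly decreases all of them. Hence $v$ is strictly short
there.

Next, let $x\in U\setminus K$ and $X\neq0$. Since $|QY_m|\leq|Y_0|$ and
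$|\Pi Y_0|\leq|Y_0|$, formula \eqref{eq:dv} and the bound \eqref{eq:C0} give
\[
|Dv\,X|\leq|Dw\,X|+2ms\,|d\chi(X)| .
\]
If $x\notin\supp d\chi$, this is less than $|X|_g$ by (W1). If $x\in\supp d\chi$, it
is at most $(1-\lambda/2)|X|_g$ by \eqref{eq:room} and \eqref{eq:s}. Finally, near
any point of $\Delta\setminus U$ we have $v=b+\Pi w$, which is strictly short by
(W2). This proves (b).

\emph{Step 4: The size of the creases.}
On the ball of radius $R$, each map $F_j^0$ agrees at every point with one of
finitely many isometries of $\R^m$. Let $\Gamma_j$ be this finite set of isometries.
It depends on $t_j$ but not on $\kappa$. Consider the finite families of smooth
functions on the chart
\[
\mathcal F_j=\{N_j\cdot(\gamma_{j-1}\circ\cdots\circ\gamma_1\circ\iota):
\gamma_i\in\Gamma_i\},\qquad1\leq j\leq m,
\]
where $\mathcal F_1=\{N_1\cdot\iota\}$. The family $\mathcal F_j$ depends only on
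$t_1,\dots,t_{j-1}$. By Sard's theorem, we can choose $t_1,\dots,t_m$ successively so
that every point of $T_j=t_j+s\Z$ is a regular value of every function in
$\mathcal F_j$.

For $\kappa\geq0$, define the compact set
\[
A_\kappa=\{x\in K:\dist(f(x),T_j)\leq\kappa\text{ for some }j\text{ and some }
f\in\mathcal F_j\}.
\]
The set $A_0$ is thin by (T1), and $A_\kappa$ decreases to $A_0$ as $\kappa\to0$. By
(T2) and Sard's theorem, we may fix $\kappa\in(0,s/2)$ such that
$c(A_\kappa)\leq\eps/2$, and such that every point of $T_j\pm\kappa$ is a regular
value of every function in $\mathcal F_j$.

Let $x\in\operatorname{int}K\setminus G_\Delta$, and let $j$ be the first index with
$\dist(z_j(x),T_j)\leq\kappa$. By Lemma \ref{lem:mirror}(ii), we have
$w_i(x)=F_i^0(w_{i-1}(x))$ for all $i<j$. Hence $z_j(x)=f(x)$ for some
$f\in\mathcal F_j$, and so $x\in A_\kappa$. Together with \eqref{eq:core}, this gives
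$c(\Delta\setminus G_\Delta)\leq\eps$.

If in addition $x\in E_\Delta$, then $f(x)\in T_j\pm\kappa$. Thus
$E_\Delta\setminus G_\Delta$ is contained in the union of $\partial K$ and countably
many regular level sets, and it is thin by (T1). This proves (c).
\end{proof}

\section{Rigidity}\label{sec:rigid}

We use the slicing inequality for Hausdorff measures \cite[Theorem 7.7]{Mattila}. If
$A\subset\R^n$, $s\geq0$, and $\pi$ is an orthogonal projection onto a hyperplane,
then
\begin{equation}\label{eq:slice}
\int^*\HH^s\big(A\cap\pi^{-1}(y)\big)\,dy\lesssim_{n,s}\HH^{n-1+s}(A).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
(1) Since $u$ is a $C^1$ immersion, it parametrizes near each point the graph of a
$C^1$ function $f$ on a ball $B\subset\R^n$. The function $f$ is smooth outside a
relatively closed set $S'\subset B$ with $\HH^{n-1}(S')=0$. By \eqref{eq:slice} with
$s=0$, almost every line in any given direction misses $S'$. Thus every closed
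segment in $B$ is a limit of parallel segments in $B\setminus S'$. In particular,
the open set $B\setminus S'$ is connected.

By the Gauss equation, the product of any two principal curvatures is positive on
$B\setminus S'$, so $\nabla^2f$ is definite there. By connectedness its sign is
constant, and we may assume that it is positive. Then $f$ is convex along every
segment in $B\setminus S'$. By continuity, $f$ is convex on $B$.

Hence $u$ is a locally convex immersion of a closed connected manifold of dimension
$n\geq2$, and it is strictly convex at the points of $M\setminus S$. By van
Heijenoort's theorem \cite{vH}, such an immersion is a homeomorphism onto the
boundary of a convex body.

(2) On $M\setminus S$, the covariant Hessian of $u$ is its second fundamental form.
In a small coordinate cube, the second derivatives of $u$ are therefore bounded
outside $S$ by some constant $\Lambda'$. Let $f$ be the restriction of a component of
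$Du$ to a segment $J$ parallel to a coordinate axis. Then $f$ is continuous, and
$|f'|\leq\Lambda'$ on $J\setminus S$. We claim that $f$ is $\Lambda'$-Lipschitz for
almost every $J$.

If $S$ has $\sigma$-finite $\HH^{n-1}$ measure, then $J\cap S$ is countable for
almost every $J$ by \eqref{eq:slice}. The claim then follows from the mean value
inequality, which allows a countable exceptional set.

In the second case, \eqref{eq:slice} gives $\HH^\theta(J\cap S)=0$ for almost every
$J$. The compact set $J\cap S$ can then be covered by finitely many disjoint
intervals $J_i$ with $\sum_i|J_i|^\theta$ arbitrarily small. For $a,b\in J$,
\[
|f(b)-f(a)|\leq\Lambda'|b-a|+[f]_{C^{0,\theta}}\sum_i|J_i|^\theta,
\]
and the claim follows again.

By continuity of $Du$, the same Lipschitz bound holds on every segment parallel to an
axis. Thus $u\in C^{1,1}$. In both cases $S$ has measure zero, so
$|\Delta_gu|\leq n\Lambda$ almost everywhere. If $|u-y_0|\leq r$ on $M$, then
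\[
n\operatorname{vol}(M)=\int_M\operatorname{tr}_g(u^*e)
=-\int_M(u-y_0)\cdot\Delta_gu\leq n\Lambda r\operatorname{vol}(M).
\]
Hence $r\geq1/\Lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} C. B\"ar and B. Hanke, \emph{Local flexibility for open partial
differential relations}, Comm. Pure Appl. Math. \textbf{75} (2022), 1377--1415.

\bibitem{Borisov} Yu. F. Borisov, \emph{Irregular $C^{1,\beta}$-surfaces with an
analytic metric}, Siberian Math. J. \textbf{45} (2004), 19--52.

\bibitem{Brehm} U. Brehm, \emph{Extensions of distance reducing mappings to piecewise
congruent mappings on $\R^m$}, J. Geom. \textbf{16} (1981), 187--193.

\bibitem{BCV} T. Buckmaster, M. Colombo and V. Vicol, \emph{Wild solutions of the
Navier--Stokes equations whose singular sets in time have Hausdorff dimension
strictly less than $1$}, J. Eur. Math. Soc. \textbf{24} (2022), 3333--3378.

\bibitem{BZ} Yu. D. Burago and V. A. Zalgaller, \emph{Isometric piecewise-linear
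embeddings of two-dimensional manifolds with a polyhedral metric into $\R^3$},
St. Petersburg Math. J. \textbf{7} (1996), 369--385.

\bibitem{CHI} W. Cao, J. Hirsch and D. Inauen, \emph{A Nash--Kuiper theorem for
isometric immersions beyond Borisov's exponent}, preprint (2025).

\bibitem{CS} W. Cao and L. Sz\'ekelyhidi Jr., \emph{Global Nash--Kuiper theorem for
compact manifolds}, J. Differential Geom. \textbf{122} (2022), 35--68.

\bibitem{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{$h$-principle
and rigidity for $C^{1,\alpha}$ isometric embeddings}, in Nonlinear Partial
Differential Equations, Abel Symp. \textbf{7}, Springer, 2012, 83--116.

\bibitem{DL} C. De Lellis, \emph{The masterpieces of John Forbes Nash Jr.}, in The
Abel Prize 2013--2017, Springer, 2019.

\bibitem{DIS} C. De Lellis, D. Inauen and L. Sz\'ekelyhidi Jr., \emph{A Nash--Kuiper
theorem for $C^{1,\frac15-\delta}$ immersions of surfaces in $3$ dimensions}, Rev.
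Mat. Iberoam. \textbf{34} (2018), 1119--1152.

\bibitem{DH} L. De Rosa and S. Haffter, \emph{Dimension of the singular set of wild
H\"older solutions of the incompressible Euler equations}, Nonlinearity \textbf{35}
(2022), 5150--5192.

\bibitem{Gromov} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem{HanHong} Q. Han and J.-X. Hong, \emph{Isometric Embedding of Riemannian
Manifolds in Euclidean Spaces}, Amer. Math. Soc., 2006.

\bibitem{vH} J. van Heijenoort, \emph{On locally convex manifolds}, Comm. Pure Appl.
Math. \textbf{5} (1952), 223--242.

\bibitem{HW} N. Hungerb\"uhler and M. Wasem, \emph{The one-sided isometric extension
problem}, Results Math. \textbf{71} (2017), 749--781.

\bibitem{Isett} P. Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math.
\textbf{188} (2018), 871--963.

\bibitem{Kuiper} N. H. Kuiper, \emph{On $C^1$-isometric imbeddings I, II}, Indag.
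Math. \textbf{17} (1955), 545--556, 683--689.

\bibitem{Mattila} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean
Spaces}, Cambridge Univ. Press, 1995.

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60}
(1954), 383--396.

\bibitem{Pog1} A. V. Pogorelov, \emph{Extrinsic Geometry of Convex Surfaces}, Amer.
Math. Soc., 1973.

\bibitem{Pog2} A. V. Pogorelov, \emph{Bendings of Surfaces and Stability of Shells},
Amer. Math. Soc., 1988.

\end{thebibliography}

\end{document}
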